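\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{setup}[thm]{Setup}
\theoremstyle{remark}
\newtheorem{clm}[thm]{Claim}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\ensuremath{\mathbb Q}}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\renewcommand{\O}{\mathscr O}
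\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fq}{\mathfrak q}
\newcommand{\sA}{\mathscr A}
\newcommand{\sF}{\mathscr F}
\newcommand{\sI}{\mathscr I}
\newcommand{\sN}{\mathscr N}
\newcommand{\sP}{\mathscr P}
\newcommand{\cK}{\mathcal K}
\newcommand{\wt}{\widetilde}
\newcommand{\rp}[1]{\lceil #1 \rceil}

\begin{document}

\title{The $F$-jumping coefficients of numerically \Q-Gorenstein varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a normal $F$-finite scheme of characteristic $p>0$. We prove that if the canonical divisor of $X$ is numerically \Q-Cartier, then all $F$-jumping numbers of all ideals on $X$ are rational. There is no restriction on the dimension or the characteristic.

It follows that $F$-jumping numbers are rational on every normal surface. On an arbitrary normal variety they become rational after removal of a closed subset of codimension at least three, the same for all ideals. By examples of Ajit, this codimension is optimal.

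The proof uses the Mordell--Lang theorem in positive characteristic to control the Frobenius pullbacks of a numerically trivial line bundle of infinite order.
\end{abstract}

\maketitle

\section{Introduction}

The test ideals $\tau(X,\fa^t)$ measure the singularities of an ideal $\fa$ on a normal variety $X$ of characteristic $p$, much as multiplier ideals do in characteristic zero. They shrink as $t$ grows, and the exponents at which they change are basic numerical invariants of $(X,\fa)$. For multiplier ideals on a \Q-Gorenstein variety, such exponents are visibly rational, because one log resolution computes all the ideals. For test ideals, rationality is a real theorem even on affine space~\cite{BMS08}.

This paper is about rationality when $K_X$ is not \Q-Cartier. We use the following terminology.

\begin{dfn}[Triples and $F$-jumping numbers]
A \emph{triple} $(X,\Delta,\fa)$ consists of a normal integral Noetherian $F$-finite scheme $X$, an effective \Q-divisor $\Delta$, and a nonzero coherent ideal sheaf $\fa$. We do not require $K_X+\Delta$ to be \Q-Cartier. A real number $\xi>0$ is an \emph{$F$-jumping number} of the triple if the big test ideals satisfy
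\[ \tau(X,\Delta,\fa^\xi)\ne\tau(X,\Delta,\fa^\lambda)\quad\text{for all }0\le\lambda<\xi. \]
\end{dfn}

In characteristic zero, the role of the canonical divisor is well understood. Urbinati~\cite{Urb12} found a threefold on which the multiplier ideals of de Fernex and Hacon~\cite{dFH09} jump at irrational numbers. Boucksom, de Fernex, Favre and Urbinati~\cite{BdFFU15} showed that one resolution still suffices if $K_X$ is \emph{numerically} \Q-Cartier, so that the jumping numbers are then rational. Graf~\cite{Gra16} deduced that on any normal variety they are rational outside a fixed subset of codimension three. Discreteness fails in general, by a recent example of Hacon and Urbinati~\cite{HU26}.

In characteristic $p$, the $F$-jumping numbers are discrete and rational if $K_X+\Delta$ is \Q-Cartier. In this generality the result is due to Schwede and Tucker~\cite{ST14}, following~\cite{BMS08, BMS09, KLZ09, BSTZ10}. It extends to the case where the anticanonical algebra is finitely generated~\cite{CEMS18}. Blickle, Schwede, Takagi and Zhang asked what happens for arbitrary normal rings~\cite[Question~6.2]{BSTZ10}. Graf and Schwede~\cite{GS18} proved discreteness for varieties with isolated non-\Q-Gorenstein points, and Ajit~\cite{Aji26} constructed irrational $F$-jumping numbers on cones of every dimension at least three. Those cones are not numerically \Q-Gorenstein, which leaves the following problem.

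\begin{ques}\label{ques}
Are $F$-jumping numbers rational whenever $K_X+\Delta$ is numerically \Q-Cartier? In particular, are they rational on normal surfaces?
\end{ques}

The comparison theorem of~\cite{dFDTT15} does not decide this, since it concerns one exponent at a time and primes that are large in terms of that exponent. Our main result answers Question~\ref{ques}.

\begin{thm}[Rationality]\label{thm:main}
Let $(X,\Delta,\fa)$ be a triple such that $K_X+\Delta$ is numerically \Q-Cartier. Then every $F$-jumping number of $(X,\Delta,\fa)$ is rational.
\end{thm}

Numerically \Q-Cartier divisors are reviewed in Section~\ref{sec:num}. The hypothesis always holds in codimension two. This gives the positive characteristic counterpart of Graf's rationality theorem.

\begin{cor}[Generic rationality]\label{cor:generic}
Let $X$ be a normal integral Noetherian $F$-finite scheme, and let $\Delta\ge0$ be a \Q-divisor. There is a closed subset $Z\subset X$ of codimension at least three such that, for every nonzero ideal sheaf $\fa$, the $F$-jumping numbers of the restriction of $(X,\Delta,\fa)$ to $X\setminus Z$ are rational.
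\end{cor}

Ajit's three-dimensional examples show that ``three'' cannot be increased. In dimension two, the question of~\cite{BSTZ10} now has a positive answer for varieties.

\begin{cor}[Surfaces]\label{cor:surface}
If $(X,\Delta,\fa)$ is a triple with $\dim X=2$, then its $F$-jumping numbers are rational. If $X$ is a variety over an $F$-finite field, they form a discrete set of rational numbers.
\end{cor}

\begin{rem}
A limit of $F$-jumping numbers is again an $F$-jumping number. Theorem~\ref{thm:main} therefore also says that any accumulation point is rational. We do not claim that there are no accumulation points.
\end{rem}

\subsection*{Outline of proof of Theorem~\ref{thm:main}}

After localizing and passing to a finite cover, $-(K_X+\Delta)$ comes from a numerically trivial line bundle $\sN$ on a modification $Y$ of the spectrum of a complete local ring. If $\xi$ is a jumping number for $\sN$, then $p\xi$ is one for $\sN^p$. When $\sN$ is torsion, only finitely many bundles $\sN^{p^e}$ occur, and the known proofs rest on this periodicity. We need a substitute for it.

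The restrictions of the $\sN^{p^e}$ to the closed fibre form an orbit of multiplication by $p$ in a Picard scheme. The theorems of Hrushovski, Moosa--Scanlon and Laurent imply that, along an arithmetic progression, this orbit is generic in a subvariety $W$ (Section~\ref{sec:orbits}). From the generic point of $W$ we build a line bundle $\sN'$ over a larger field. It is not periodic, but one of its Frobenius pullbacks is conjugate to it under a field automorphism. A twisted form of Gabber's stabilization theorem (Section~\ref{sec:twisted}) shows that the jumping numbers of $\sN'$ are discrete and rational. Finitely many identities between modules certify this fact, and these identities specialize (Section~\ref{sec:thick}).

The specialization recovers $\sN$ only on the closed fibre, whereas a given jump may be seen only on a high thickening of it. We close this gap with another finite cover, provided by Bhatt's theorem on killing cohomology.

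\section{Notation and conventions}\label{sec:notation}

Rings and schemes have characteristic $p>0$. The letter $q$ denotes a power $p^r$ with $r\ge1$. Recall that Noetherian $F$-finite rings are excellent.

\subsection*{Traces}
Let $R$ be a normal $F$-finite semilocal domain with fraction field $\cK$, and put $X=\Spec R$. For a \Q-divisor $D$ we write
\[ R(D)=\{f\in\cK^\times \mid \dv f+D\ge0\}\cup\{0\}. \]
We fix a canonical module $\omega_R=R(K_X)\subset\cK$. The trace of Frobenius $F_*\omega_R\to\omega_R$ extends to an additive map $T\colon\cK\to\cK$ with $T(f^pg)=fT(g)$. Thus $T$ takes $R$-submodules to $R$-submodules. If $Y\to X$ is proper and birational with $Y$ normal, then $\omega_Y$ is a subsheaf of $\cK$ and $T(\omega_Y)\subset\omega_Y$.

A \emph{finite cover} is a finite surjective morphism $\wt Y\to Y$ of normal integral schemes. It need not be separable. Duality gives a nonzero $\cK$-linear map $\Tr\colon\wt\cK\to\cK$ that sends $\omega_{\wt Y}$ into $\omega_Y$ and satisfies $\Tr\circ\,\wt T=T\circ\Tr$; see~\cite[Sec.~2]{BST15}.

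\subsection*{Relatively perfect extensions}
A flat map $R\to R'$ of Noetherian $F$-finite rings is \emph{relatively perfect} if $F_*R\otimes_RR'\to F_*R'$ is bijective. Such a map is regular. Localizations and completions are examples. A field extension $K\subset K'$ is relatively perfect if it is separable and $K'=K\cdot K'^p$. In that case, for $R$ finite over $K[[x_1,\dots,x_d]]$, so is
\[ R\longrightarrow R\,\widehat\otimes_KK':=R\otimes_{K[[x]]}K'[[x]]. \]
We extend $\omega_R$ and $T$ along relatively perfect maps by base change.

\subsection*{Picard schemes}
For a projective scheme $V$ over a field $K$, the numerically trivial line bundles are parametrized by a commutative group scheme $\Pic^\tau_{V/K}$ of finite type. A universal bundle exists \'etale locally, and points over separably closed fields are isomorphism classes of line bundles. See~\cite{Kle05} and~\cite[Exp.~XIII]{SGA6}. We write the group law additively.

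\section{Numerically \Q-Cartier divisors}\label{sec:num}

A \Q-Cartier divisor is \emph{numerically trivial} for a projective morphism $\pi$ if it has degree zero on every curve in every fibre of $\pi$. Since ampleness is open, numerical triviality on the fibre over a point implies numerical triviality over its generizations. Over a local base it is thus enough to check the closed fibre.

\begin{dfn}[Numerically \Q-Cartier divisors]
A \Q-divisor $\Gamma$ on a normal scheme $X$ is \emph{numerically \Q-Cartier at $x$} if there are a projective birational morphism $\pi\colon Y\to\Spec\O_{X,x}$, with $Y$ normal, and a $\pi$-numerically trivial \Q-Cartier \Q-divisor $\Gamma_Y$ with $\pi_*\Gamma_Y=\Gamma$. It is \emph{numerically \Q-Cartier} if this holds at every point.
\end{dfn}

This is the notion of~\cite{BdFFU15}, stated locally and without resolutions. With $R=\O_{X,x}$, the negativity lemma~\cite[Sec.~2]{BMP23} shows that $\dv_Yf\ge n\Gamma_Y$ if and only if $\dv_Xf\ge n\Gamma$. If $\Gamma_Y$ is Cartier, this says
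\begin{equation}\label{eq:neg}
H^0(Y,\O_Y(-n\Gamma_Y))=R(-n\Gamma)\qquad(n\ge0).
\end{equation}

\begin{exm}[Cones]
Let $V$ be a smooth projective variety with an ample divisor $L$. Assume that $K_V\equiv sL$ for some $s\in\Q$, as happens whenever $V$ has Picard number one. The cone $\Spec\bigoplus_n H^0(V,nL)$ is numerically \Q-Gorenstein, but it is \Q-Gorenstein only if $K_V\sim_\Q sL$; compare~\cite[Sec.~3]{Gra16}. Theorem~\ref{thm:main} applies to all ideals on this cone, homogeneous or not.
\end{exm}

\section{Non-\Q-Gorenstein test ideals}\label{sec:test}

The results of this section are standard; see~\cite{HT04, BSTZ10, ST14}. Since they are often stated for \Q-Cartier divisors only, we include the arguments. Let $R$ be as in Section~\ref{sec:notation}, and let $\fa\ne0$ be an ideal generated by $\mu$ elements.

\subsection{Test elements}
Call $0\ne c\in R$ a \emph{test element} if for every $0\ne d\in\cK$ we have $c\in T^i(dR)$ for all $i\gg0$. Nonzero multiples of test elements are test elements.

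To construct one, choose $g\ne0$ such that $R_g$ is regular and $(\omega_R)_g=R_g$, and choose $a\ge1$ with $g^a\in T(R)$. Then $g^{2a}\in T(g^{ap}R)\subset T(g^{2a}R)$, so $g^{2a}\in T^j(R)$ for all $j$. Given $d$, strong $F$-regularity of $R_g$ yields $i,N$ with $g^N\in T^i(dR)$. For $p^j\ge N$ we obtain
\[ g^{2a+1}\in T^j(g^{p^j}R)\subset T^{i+j}(dR). \]
So $c=g^{2a+1}$ is a test element. The same element works in every normal domain that is relatively perfect over $R$.

\subsection{Test modules}
For any \Q-divisor $\Gamma$ and any $t\ge0$, put
\[ \tau(\Gamma,t):=\sum_{j\ge0}T^j\big(c\cdot\fa^{\rp{tp^j}}\cdot R(-p^j\Gamma)\big). \]
For $d\ne0$ and $i\gg0$, the $j$-th summand is contained in $T^{i+j}\big(d\cdot\fa^{\rp{tp^{i+j}}}R(-p^{i+j}\Gamma)\big)$. Hence the sum is independent of the test element $c$, and it does not change if $j$ is restricted to an infinite subset of $\N$. Taking $c\in\omega_R$ shows that it is a fractional ideal.

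\begin{prp}[Basic properties of test modules]\label{prp:basic}
\leavevmode
\begin{enumerate}
\item\label{b:ideal} For $\Delta\ge0$ we have $\tau(X,\Delta,\fa^t)=\tau(K_X+\Delta,t)$.
\item\label{b:right} The module $\tau(\Gamma,t)$ decreases with $t$, and $\tau(\Gamma,t+\varepsilon)=\tau(\Gamma,t)$ for small $\varepsilon>0$.
\item\label{b:frob} We have $\tau(\Gamma,t)=T(\tau(p\Gamma,pt))$ and $\tau(\Gamma+\dv f,t)=f\cdot\tau(\Gamma,t)$.
\item\label{b:skoda} If $t\ge\mu$, then $\tau(\Gamma,t)=\fa\cdot\tau(\Gamma,t-1)$.
\item\label{b:base} Test modules commute with relatively perfect base change.
\item\label{b:cover} If $\wt\Gamma$ is the pullback of $\Gamma$ to a finite cover $\Spec\wt R$, then $\Tr(\tau(\wt\Gamma,t))=\tau(\Gamma,t)$.
\end{enumerate}
\end{prp}

\begin{proof}
For $\Gamma=K_X+\Delta$ and any nonzero $d\in\tau(X,\Delta,\fa^t)$, the usual description of the big test ideal reads
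\[ \tau(X,\Delta,\fa^t)=\sum_{j\ge0}T^j\big(d\cdot\fa^{\rp{t(p^j-1)}}R(-(p^j-1)\Gamma)\big). \]
The modules inside the parentheses here and in the definition of $\tau(\Gamma,t)$ are contained in each other after multiplication by an element independent of $j$. This proves~(\ref{b:ideal}).

For~(\ref{b:right}), compute $\tau(\Gamma,t)$ with the test element $cf$, where $0\ne f\in\fa$. Finitely many summands suffice, and they lie in $\tau(\Gamma,t+\varepsilon)$. Item~(\ref{b:frob}) is immediate. Item~(\ref{b:skoda}) holds summand by summand, because $\fa^n=\fa^{[p^j]}\fa^{n-p^j}$ for $n\ge\mu p^j$. Item~(\ref{b:base}) also holds summand by summand.

For~(\ref{b:cover}), choose a $\cK$-basis of $\wt\cK$ inside $\wt R$. Bounding coordinates at the height one primes of $R$, we find $h\ne0$ with
\[ h\cdot\wt R(-p^j\wt\Gamma)\subset R(-p^j\Gamma)\cdot\wt R\subset\wt R(-p^j\wt\Gamma)\qquad\text{for all }j. \]
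So $\tau(\wt\Gamma,t)$ can be computed with the middle modules. For a test element $\wt c$ of $\wt R$, its trace is then $\sum_jT^j\big(\Tr(\wt c\wt R)\cdot\fa^{\rp{tp^j}}R(-p^j\Gamma)\big)$. We may choose $\wt c$ so that $0\ne\Tr(\wt c\wt R)\subset cR$, and the claim follows.
\end{proof}

\section{Orbits of multiplication by $p$}\label{sec:orbits}

In this section, $B$ is a commutative group scheme of finite type over an algebraically closed field of characteristic $p$. We use three forms of the Mordell--Lang theorem.

\begin{itemize}
\item (Hrushovski~\cite[Thm.~1.1]{Hru96}.) Let $Z$ be an irreducible subvariety of a semiabelian variety $G$ that meets a finitely generated subgroup in a dense set. Then $Z$ is a translate of $h^{-1}(Z_0)$. Here $h\colon G_1\to G_0$ is a surjective homomorphism from a semiabelian subvariety $G_1\subset G$ to a semiabelian variety defined over a finite field, and $Z_0\subset G_0$ is a subvariety.
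\item (Moosa--Scanlon~\cite[Thm.~B]{MS04}.) Let $G_0$ be a semiabelian variety defined over a finite field, with Frobenius endomorphism $\mathsf F$. A subvariety meets a finitely generated $\Z[\mathsf F]$-submodule in a finite union of sets
\begin{equation}\label{eq:Fset}
\big\{a_0+\mathsf F^{\delta_1n_1}a_1+\dots+\mathsf F^{\delta_sn_s}a_s\ \big|\ n_i\in\N\big\}+\Lambda,
\end{equation}
where the $a_i$ are points of $G_0$, the $\delta_i$ are positive integers, and $\Lambda$ is a subgroup of the submodule.
\item (Laurent~\cite{Lau84}.) Consider a finite system of equations $\sum_jc_j\chi_j(\mathbf n)=0$, with $c_j\in\mathbb C$ and characters $\chi_j\colon\Z^m\to\mathbb C^\times$. Its solution set is a finite union of cosets of subgroups of $\Z^m$.
\end{itemize}

Combining these theorems to study return times is a known method; see~\cite{CGSZ21, XY24}. We need the following instance.

\begin{prp}[Return times]\label{prp:return}
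For $P\in B$ and a closed subset $Z\subset B$, the set $\{e\in\N\mid p^eP\in Z\}$ is eventually periodic.
\end{prp}

\begin{proof}
For $a\gg0$, multiplication by $p$ is surjective on $G=p^aB^\circ_{\mathrm{red}}$. Thus $G$ contains no additive subgroup and is semiabelian. Some positive multiple of $P$ lies in $G$. As $G$ is divisible, $P$ is the sum of a point of $G$ and a torsion point. The orbit of a torsion point is eventually periodic. After translating $Z$, we may therefore assume $B=G$.

Replacing $Z$ by the components of the closure of $Z\cap\Z P$, we may assume that Hrushovski's theorem applies. The case where $Z$ is a point is clear. Otherwise $Z$ contains two multiples of $P$, so a positive multiple of $P$ lies in $G_1$. Discarding a torsion point as before, we reduce to $P\in G_1$. Applying $h$, we reduce further to $B=G_0$.

It remains to consider the condition that $p^eP$ lies in a set~\eqref{eq:Fset}. Enlarge the finite field $\F_{q_0}$ beforehand so that the toric part of $G_0$ splits. Then $\mathsf F$ is annihilated by $(x-q_0)\,m(x)$, where $m$ is its minimal polynomial on the abelian quotient. This polynomial has simple nonzero roots.

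Let $M$ be the $\Z[\mathsf F]$-module generated by $P$ and the $a_i$. The group $M/\Lambda$ is finitely generated, and our condition is the equation
\[ p^eP=a_0+\sum_i\mathsf F^{\delta_in_i}a_i\qquad\text{in }M/\Lambda. \]
In the free part, this is a system of equations in $(e,n_1,\dots,n_s)$ to which Laurent's theorem applies. In the finite part, each term is eventually periodic in its variable. So the solutions in $\N^{s+1}$ are described by linear equations, inequalities and congruences. The projection of such a set to the $e$-axis is eventually periodic.
\end{proof}

\begin{dfn}[Recurrent points]
A point $P\in B$ is \emph{$q$-recurrent} if every closed subset that contains $q^eP$ for infinitely many $e$ contains it for all $e\ge0$.
\end{dfn}

In that case the closure $W$ of $\{q^eP\}_{e\ge0}$ is irreducible, $qW$ is dense in $W$, and every dense open subset of $W$ contains $q^eP$ for all $e\gg0$. Homomorphisms preserve recurrence. Over a separably closed field, we define recurrence by passing to the algebraic closure.

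\begin{cor}[Recurrent roots]\label{cor:roots}
For every $P\in B$ there are $e_1\ge0$ and a power $q$ of $p$ with the following property. For each $n\ge0$, there is a $q$-recurrent point $P_n$ with $q^nP_n=p^{e_1}P$.
\end{cor}

\begin{proof}
Let $W$ be minimal among the closed sets containing $p^eP$ for infinitely many $e$. It is irreducible. By Proposition~\ref{prp:return}, there are $e_1$ and $q$ such that $q^ep^{e_1}P\in W$ for all $e\ge0$. By minimality, every infinite subsequence of these points is dense in $W$. In particular, $qW$ is a dense subset of $W$.

The set $W$ lies in a coset of the semiabelian variety $G$ above, and multiplication by $q$ is finite on that coset. Hence $qW=W$. Any $P_n\in W$ with $q^nP_n=p^{e_1}P$ is then $q$-recurrent.
\end{proof}

\section{A twisted stabilization theorem}\label{sec:twisted}

Gabber~\cite{Gab04} proved that the iterated images of a Cartier operator stabilize, and Blickle~\cite{Bli13} extended this to algebras of such operators. We need to allow a twist by an automorphism of the coefficient field. The twist moves prime ideals, so the usual localization argument is unavailable. We use completeness instead.

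\begin{thm}[Twisted stabilization]\label{thm:twisted}
Let $L$ be a field and $A=L[[x_1,\dots,x_d]]$. Let $\psi$ be a continuous endomorphism of $A$ such that $\psi(x_i)=x_i^q$, $\psi(L)\subset L$ and $[L:\psi(L)]<\infty$. Let $M$ be a finite $A$-module with additive maps $\Phi_1,\dots,\Phi_s\colon M\to M$ satisfying
\[ \Phi_i(\psi(f)m)=f\,\Phi_i(m)\qquad(f\in A,\ m\in M). \]
Then the chain of submodules $M_0=M$, $M_{n+1}=\sum_i\Phi_i(M_n)$ stabilizes.
\end{thm}

\begin{proof}
We use induction on $d$, the case $d=0$ being trivial. Suppose first that $M$ is torsion. By Weierstrass preparation, $M$ is finite over $L[[y_1,\dots,y_{d-1}]]$ for suitable $y_i=x_i-x_d^{n_i}$. Since $\psi(y_i)=y_i^q$, the induction hypothesis applies.

In general, replace $M$ by some $M_n$, so that all terms of the chain have the same rank. The submodule $M_\infty=\bigcap_nM_n$ is preserved by the $\Phi_i$. By the torsion case, it suffices to show that $M/M_\infty$ is torsion. If it is not, there is a nonzero $\lambda\in\Hom_A(M,A)$ vanishing on $M_\infty$. Let $\fm$ be the maximal ideal of $A$. By Chevalley's lemma,
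\begin{equation}\label{eq:chev}
\text{for every $N$ there is an $n$ with }\lambda(M_n)\subset\fm^N.
\end{equation}

The $A$-module $\psi_*A$ is free. Its dual is generated over $\psi_*A$ by a map $\theta$ that sends a monomial $bx^I$ to a scalar multiple of $x^{(I-(q-1)\mathbf 1)/q}$, or to zero if this exponent is not integral. The iterate $\theta^n$ plays the same role for $\psi^n$. Therefore, for any ideal $J$,
\begin{equation}\label{eq:root}
\theta^n(J)\subset\fm^N\quad\Longrightarrow\quad J\subset\psi^n(\fm^N)A\subset\fm^{Nq^n}.
\end{equation}

For $\alpha\in\Hom_A(M,A)$, let $\nu(\alpha)$ be the $\fm$-adic order of the ideal $\alpha(M)$. By duality, $\alpha\circ\Phi_i=\theta\circ\alpha_i$ for some $\alpha_i\in\Hom_A(M,A)$. Fix $h\ne0$ with $hM\subset M_1$. Then $h\,\alpha(M)\subset\sum_i\theta(\alpha_i(M))$, and comparing orders gives
\[ \min_i\nu(\alpha_i)\le q\,\nu(\alpha)+C,\qquad\text{where }C=q\ord h+d(q-1). \]
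Apply this $n$ times, starting from $\lambda$. We obtain indices $i_1,\dots,i_n$ and $\beta\in\Hom_A(M,A)$ with
\[ \lambda\circ\Phi_{i_1}\circ\dots\circ\Phi_{i_n}=\theta^n\circ\beta,\qquad\nu(\beta)\le q^n(\nu(\lambda)+C). \]
By~\eqref{eq:root}, an inclusion $\lambda(M_n)\subset\fm^N$ forces $N\le\nu(\lambda)+C$. This contradicts~\eqref{eq:chev}.
\end{proof}

\section{Line bundles on thickened fibres}\label{sec:thick}

This section and the next take place in the following situation.

\begin{setup}\label{setup}
Let $(R,\fm)$ be a complete normal $F$-finite local domain of positive dimension, and let $K\subset R$ be a separably closed field over which $R/\fm$ is finite. Let $\fa\ne0$ be an ideal with $\mu$ generators. Let $\pi\colon Y\to\Spec R$ be projective and birational with $Y$ normal, and let $\fq$ be an $\fm$-primary ideal such that $\sI=\fq\O_Y$ is invertible. We write $Y_k\subset Y$ for the subscheme defined by $\sI^k$. It is projective over $K$. Put $B=\Pic^\tau_{Y_1/K}$.
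\end{setup}

A finite cover $\wt Y\to Y$ gives a new instance of the setup, with $\wt R=H^0(\wt Y,\O_{\wt Y})$ and the extended ideals $\fa\wt R$ and $\fq\wt R$. Its field may be taken to be any finite extension of $K$ inside $\wt R$.

\subsection{Jumps of bounded order}
Call an invertible subsheaf $\sN=\O_Y(-\Gamma_Y)\subset\cK$ \emph{admissible} if it is $\pi$-numerically trivial. For such a sheaf put
\[ \tau(\sN,t):=\tau(\pi_*\Gamma_Y,t),\qquad H_k(\sN):=H^0(Y,\omega_Y\cdot\sN\cdot\sI^k)\subset\cK. \]
The sheaf $\sI$ is globally generated. By Fujita vanishing~\cite{Fuj83}, there is an ample line bundle $\sA$ on $Y$ such that
\begin{equation}\label{eq:fujita}
H^a(Y_1\otimes_KL,\ \sA\otimes\sI^i\otimes P)=0\qquad(a>0,\ i\ge0)
\end{equation}
for all fields $L\supset K$ and all numerically trivial $P$. Indeed, this holds at the closed points of $B$, hence at all its points by semicontinuity. Embed $\sA$ into $c\O_Y\cap\omega_Y$, where $c$ is the test element constructed in Section~\ref{sec:test}. It contains $d\O_Y$ for some $d\ne0$. So~\eqref{eq:neg} gives
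\begin{equation}\label{eq:sum}
\tau(\sN,t)=\sum_jT^j\big(\fa^{\rp{tp^j}}\cdot H^0(Y,\sA\cdot\sN^{p^j})\big)\subset H_0(\sN),
\end{equation}
where $j$ may run through any infinite subset of $\N$.

\begin{dfn}[Order of a jump]
A number $\xi>0$ is a \emph{jump of $\sN$ at order $k$} if $\tau(\sN,\lambda)\not\subset\tau(\sN,\xi)+H_k(\sN)$ for all $\lambda<\xi$.
\end{dfn}

\begin{lem}[Persistence of jumps]\label{lem:persist}
Let $\xi$ be a jump of $\sN$ at order $k$. Then it is a jump at every higher order, and it is a jump at order $k$ of the pullback of $\sN$ to any finite cover. Moreover, $p\xi$ is a jump of $\sN^p$ at order $pk$.
\end{lem}

\begin{proof}
We have $H_{k+1}(\sN)\subset H_k(\sN)$, $\Tr(H_k(\wt\sN))\subset H_k(\sN)$ and $T(H_{pk}(\sN^p))\subset H_k(\sN)$. Now use items~(\ref{b:cover}) and~(\ref{b:frob}) of Proposition~\ref{prp:basic}.
\end{proof}

\subsection{Lifting and trivializing}
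Let $S$ be a $K$-scheme and $P$ a line bundle on $Y_k\times S$. The $j$-th absolute Frobenius of $Y_{kp^j}\times S$ factors through $Y_k\times S$. We denote the resulting pullback of $P$ to $Y_{kp^j}\times S$ by $P^{[p^j]}$. As in the construction of Teichm\"uller representatives, its transition functions are the $p^j$-th powers of arbitrary lifts of those of $P$. This operation commutes with base change in $S$ and with finite covers. For $P$ on $Y_1\times S$ and $J\ge J_0$ we have
\begin{equation}\label{eq:restrict}
P^{[q^J]}\big|_{Y_{q^{J_0}}\times S}\cong(q^{J-J_0}P)^{[q^{J_0}]}.
\end{equation}

\begin{lem}[Trivialization on a cover]\label{lem:triv}
Let $M$ be a line bundle on $Y_k$ that is trivial on $Y_1$. Then $M$ becomes trivial on $\wt Y_k$ for some finite cover $\wt Y\to Y$.
\end{lem}

\begin{proof}
We first check that for $a,i>0$, the group $H^a(Y,\sI^i)$ is killed by a finite cover. Generators of $\fq$ define a proper morphism $\varphi\colon Y\to\mathbb P^s_R$ with $\varphi^*\O(1)=\sI$. By~\cite[Thm.~1.5]{Bha12}, there is a finite cover $Y^+\to Y$, with induced map $\varphi^+$ to $\mathbb P^s_R$, such that $\tau_{\ge1}R\varphi_*\O_Y\to\tau_{\ge1}R\varphi^+_*\O_{Y^+}$ is zero. Pullback of $H^a(Y,\sI^i)$ to $Y^+$ therefore factors through $H^a(V,\O_V(i))$, where $V$ is the Stein factorization of $\varphi^+$. Since $\O_V(1)$ is ample, a power of Frobenius kills this last group.

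Killing first $H^2(\sI^{i+1})$ and then $H^1(\sI^i)$, we see that $H^1(Y,\sI^i/\sI^{i+1})$ is also killed by a finite cover. If $M$ is trivial on $Y_i$, with $1\le i<k$, then its restriction to $Y_{i+1}$ comes from a class in this group. The lemma follows by induction on $i$.
\end{proof}

\subsection{Specialization}
An \emph{expression} is an $\O_Y$-linear map $u\colon\sF\to\omega_Y$, where $\sF$ is a finite direct sum of sheaves $F^j_*\sA$. For $\sN$ admissible, let $E_u(\sN)\subset H_0(\sN)$ be the image of $H^0(Y,\sF\otimes\sN)$. By the projection formula, every finite partial sum of~\eqref{eq:sum} equals $E_u(\sN)$ for an expression $u$ that does not depend on $\sN$.

For a numerically trivial line bundle $M$ on $Y_k\otimes_KL$, let $E_u(M)$ be the image of
\[ H^0(\sF\otimes M)\longrightarrow H^0(\omega_Y\otimes M), \]
and put $h_u(M)=\dim_LE_u(M)$. We have
\begin{equation}\label{eq:van}
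H^a(Y_k\otimes_KL,\ \sF\otimes\sI^i\otimes M)=0\qquad(a>0,\ i\ge0).
\end{equation}
To see this, take $\sF=F^j_*\sA$. The projection formula turns the left side into the cohomology of a line bundle on $Y_{kp^j}\otimes_KL^{(j)}$, where $L^{(j)}=F^j_*K\otimes_KL$ is an Artinian ring. Filter it by powers of $\sI$ and by a composition series of $L^{(j)}$. All graded pieces are covered by~\eqref{eq:fujita}.

By~\eqref{eq:van}, sections of $\sF\otimes M$ extend from smaller thickenings. As $R$ is complete, the theorem on formal functions then gives
\begin{equation}\label{eq:dim}
h_u(\sN|_{Y_k})=\dim_K\big(E_u(\sN)+H_k(\sN)\big)/H_k(\sN).
\end{equation}

The point of the next statement is that one open set works for all thickenings.

\begin{prp}[Uniform specialization]\label{prp:spec}
Let $W\subset B$ be an integral closed subscheme such that $qW$ is a dense subset of $W$, and let $u$ be an expression. There are an integer $J_0$, a dense open subset $W^\circ\subset W$, and numbers $h(k)$ with the following property. If $J\ge J_0$, and $P$ is a point of $W$ over a separably closed field with $q^{J-J_0}P\in W^\circ$, then
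\[ h_u\big(P^{[q^J]}|_{Y_k}\big)=h(k)\qquad\text{for all }k\le q^J. \]
\end{prp}

\begin{proof}
Fix $J$ and $k\le q^J$. On an \'etale cover of $W$ carrying a universal bundle $\sP$, the spaces $H^0(\sF\otimes P^{[q^J]}|_{Y_k})$ form a vector bundle, by~\eqref{eq:van}. By cohomology and base change, the spaces $H^0(\omega_Y\otimes P^{[q^J]}|_{Y_k})$ locally embed functorially into the fibres of a vector bundle. Thus $h_u(P^{[q^J]}|_{Y_k})$ is the rank of a map of vector bundles, and it is at most its generic value $h(k)$. By~\eqref{eq:restrict}, this value does not depend on $J$.

For the opposite inequality we use leading terms. Given $M$ on $Y_k\otimes L$ and $i<k$, let
\[ I_i(M):=\ker\big(E_u(M|_{Y_{i+1}})\to E_u(M|_{Y_i})\big)\ \subset\ H^0(\omega_Y\otimes\sI^i/\sI^{i+1}\otimes M). \]
By~\eqref{eq:van}, the map in this formula is surjective, so $h_u(M)=\sum_{i<k}\dim I_i(M)$. Also, multiplication by the generators of $\fq$ sends $I_i(M)$ into $I_{i+1}(M)$ when $i+1<k$.

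Over an algebraic closure of $K(W)$, choose generic points $P_0,P_{-1},\dots$ of $W$ with $qP_{-J-1}=P_{-J}$. The bundles $P_{-J}^{[q^J]}$ form a compatible system. Their leading terms form a graded submodule
\[ I=\bigoplus_{i\ge0}I_i\ \subset\ \bigoplus_{i\ge0}H^0(\omega_Y\otimes\sI^i/\sI^{i+1}\otimes P_0). \]
The right side is a finite module over a polynomial ring on the generators of $\fq$. So we can choose $J_0$ such that $I$ is generated in degrees less than $q^{J_0}$.

Now let $U$ be integral, affine and \'etale over $W$, with a universal bundle $\sP$. Consider the finite graded module
\[ \mathbf G=\bigoplus_{i\ge0}H^0\big(Y_1\times U,\ \omega_Y\otimes\sI^i/\sI^{i+1}\otimes\sP^{q^{J_0}}\big). \]
The analogous higher cohomology modules are finite too. By generic flatness, after shrinking $U$ we may assume the following.
\begin{itemize}
\item The module $\mathbf G$ is flat over $U$ and commutes with base change.
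\item For $i<q^{J_0}$, the spaces $I_i(P^{[q^{J_0}]})$ form a subbundle of $\mathbf G_i$.
\item The quotient of $\mathbf G$ by the submodule that these subbundles generate is flat over $U$.
\end{itemize}
Let $W^\circ$ be the image of $U$. At each of its points, the leading terms of degree less than $q^{J_0}$ generate a module with the same Hilbert function as $I$.

If $q^{J-J_0}P\in W^\circ$, then~\eqref{eq:restrict} now gives $\dim I_i(P^{[q^J]})\ge\dim I_i$ for all $i<q^J$. Summing over $i<k$ completes the proof.
\end{proof}

\section{Rationality for recurrent line bundles}

We keep Setup~\ref{setup}. The following special case is the core of Theorem~\ref{thm:main}.

\begin{thm}[Recurrent case]\label{thm:rec}
Let $\sN$ be admissible. Assume that $\sN|_{Y_{q^n}}\cong P^{[q^n]}$ for a $q$-recurrent point $P\in B(K)$. Then every jump of $\sN$ at order $q^n$ is rational.
\end{thm}

\subsection{Proof of Theorem~\ref{thm:rec}}
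Write $q=p^r$. There are four steps.

\subsubsection*{Step 1: The generic line bundle}
Let $W\subset B$ be the reduced closure of $\{q^eP\}_{e\ge0}$. It is irreducible and its $K$-points are dense, so $K(W)$ is separable over $K$. Multiplication by $q$ induces a $K$-endomorphism $\sigma$ of $K(W)$. Its differential vanishes, so $\sigma(K(W))\subset K\cdot K(W)^p$.

Let $K'$ be a separable closure of the direct limit of
\[ K(W)\xrightarrow{\ \sigma\ }K(W)\xrightarrow{\ \sigma\ }\cdots. \]
Then $\sigma$ extends to a $K$-automorphism of $K'$, and $K'$ is relatively perfect over $K$. The embeddings $\sigma^j\colon K(W)\to K'$, for $j\in\Z$, define generic points $P_j\in W(K')$ with
\[ qP_j=P_{j+1}=\sigma(P_j). \]

Put $R'=R\,\widehat\otimes_KK'$ and $Y'=Y\otimes_RR'$. This is again an instance of Setup~\ref{setup}. The test element $c$, the sheaf $\sA$ and all expressions carry over by base change. The automorphism $\sigma$ acts on $R'$ and on $Y'$. It commutes with $T$ and preserves $\fa R'$.

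Since $R'$ is complete, $\Pic Y'=\varprojlim\Pic Y'_k$. By~\eqref{eq:restrict}, there is thus an admissible sheaf $\sN'$ on $Y'$ with
\[ \sN'|_{Y'_{q^J}}\cong P_{-J}^{[q^J]}\qquad\text{for all }J\ge0. \]
The sheaves $\sigma(\sN')$ and $\sN'^q$ are isomorphic on every $Y'_k$, hence on $Y'$. So $\sN'^q=g\cdot\sigma(\sN')$ for a rational function $g$. Write $\tau'(t)=\tau(\sN',t)$. Proposition~\ref{prp:basic}(\ref{b:frob}) gives
\begin{equation}\label{eq:self}
\tau'(t)=\Phi(\tau'(qt)),\qquad\text{where }\Phi(m):=T^r(g\cdot\sigma(m)).
\end{equation}
With $\psi(f)=\sigma^{-1}(f)^q$, we have $\Phi(\psi(f)m)=f\,\Phi(m)$.

\subsubsection*{Step 2: The generic jumping numbers}
Let $\Sigma$ be the set of jumping numbers of $\tau'$.

\begin{clm}\label{clm:generic}
We have $\Sigma\subset\frac1N\Z$ for some $N\ge1$.
\end{clm}

\begin{proof}[Proof of Claim~\ref{clm:generic}]
We follow the pattern of~\cite{BMS09, KLZ09}. By right continuity, $\Sigma$ is closed and well-ordered, hence countable. By~\eqref{eq:self} it is stable under multiplication by $q$. By Proposition~\ref{prp:basic}(\ref{b:skoda}), if $\xi\in\Sigma$ and $\xi>\mu$, then $\xi-1\in\Sigma$. The set $\Sigma^*\subset\Sigma$ of accumulation points inherits these properties.

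Suppose that $\rho\in\Sigma^*$ is rational. After multiplying $\rho$ by a power of $q$, we may assume that $\rho\ge\mu$ and that $(Q-1)\rho\in\Z$ for some $Q=q^a$ with $a\ge1$. For $0<\delta\le1$ we have
\[ \tau'(\rho-\delta/Q)=\Phi^a\big(\tau'(Q\rho-\delta)\big)=\Phi^a\big(\fa^{(Q-1)\rho}\cdot\tau'(\rho-\delta)\big). \]
Let $x$ be a system of parameters of $R$, and let $f_1,\dots,f_s$ generate $\fa^{(Q-1)\rho}$. Apply Theorem~\ref{thm:twisted} to the ring $K'[[x]]$, the endomorphism $\psi^a$, the module $\tau'(\rho-1)$, and the maps $m\mapsto\Phi^a(f_im)$. It shows that the chain $\tau'(\rho-Q^{-j})$ stabilizes. This contradicts $\rho\in\Sigma^*$.

The image of $\Sigma^*$ in $\R/\Z$ is compact, countable, and stable under multiplication by $q$. If it is nonempty, it contains a minimal nonempty closed stable subset. That subset has an isolated point, and every forward orbit in it is dense. So the isolated point is periodic, and hence rational, which we have excluded. Thus $\Sigma^*=\emptyset$.

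It follows that $\Sigma\cap[0,\mu]$ is finite. The image of $\Sigma$ in $\R/\Z$ is therefore finite. Being stable under multiplication by $q$, it consists of torsion points.
\end{proof}

\subsubsection*{Step 3: Specializing finitely many identities}
Put $\sN_e=\sN^{q^e}$. For submodules of $H_0(\sN_e)$, we write $\equiv_e$ for equality modulo $H_{q^{n+e}}(\sN_e)$. This relation is preserved by sums and by multiplication with $\fa$. The map $T^r$ turns $\equiv_{e+1}$ into $\equiv_e$.

\begin{clm}\label{clm:transfer}
If $u,v$ are expressions with $E_u(\sN')=E_v(\sN')$, then $E_u(\sN_e)\equiv_eE_v(\sN_e)$ for all $e\gg0$.
\end{clm}

\begin{proof}[Proof of Claim~\ref{clm:transfer}]
Put $J=n+e$. On the thickenings of order $q^J$, the sheaf $\sN_e$ restricts to $P^{[q^J]}$ and $\sN'$ restricts to $P_{-J}^{[q^J]}$. Apply Proposition~\ref{prp:spec} to $u$, $v$ and $u\oplus v$. Its hypothesis holds for the generic point $P_{-J}$. By recurrence, it holds for $P$ once $e$ is large.

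The numbers $h_u$, $h_v$ and $h_{u\oplus v}$ agree for $P_{-J}^{[q^J]}$, so they agree for $P^{[q^J]}$. Since $E_{u\oplus v}=E_u+E_v$, the claim follows from~\eqref{eq:dim}.
\end{proof}

Consider the partial sums
\[ S^m_e(t):=\sum_{j=0}^mT^{rj}\big(\fa^{\rp{tq^j}}\cdot H^0(Y,\sA\cdot\sN_{e+j})\big). \]
Their union over $m$ is $\tau(\sN_e,t)$. They satisfy
\begin{align}
S^{m+1}_e(t)&=S^0_e(t)+T^r\big(S^m_{e+1}(qt)\big),\label{eq:rec}\\
S^m_e(t)&=\fa\cdot S^m_e(t-1)\qquad\text{for }t\ge\mu.\label{eq:sk}
\end{align}
Choose $m$ such that the $m$-th partial sum for $\sN'$ equals $\tau'(t)$ for the finitely many $t\in\frac1{qN}\Z\cap[0,\mu]$. By Claim~\ref{clm:generic}, $\tau'$ is constant on $[\rho-\frac1N,\rho)$ for every positive $\rho\in\frac1N\Z$. So Claim~\ref{clm:transfer} yields an $e_0$ such that, for all $e\ge e_0$,
\begin{align}
S^{m+1}_e(t)&\equiv_eS^m_e(t)&&\text{for }t\in\tfrac1{qN}\Z_{\ge0},\label{eq:c1}\\
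S^m_e\big(\rho-\tfrac1N\big)&\equiv_eS^m_e\big(\rho-\tfrac1{qN}\big)&&\text{for }\rho\in\tfrac1N\Z_{>0}.\label{eq:c2}
\end{align}
The claim is needed only for $t,\rho\le\mu$. The remaining cases follow from~\eqref{eq:sk}.

\subsubsection*{Step 4: End of proof}
By~\eqref{eq:rec} and induction, \eqref{eq:c1} remains true for all larger $m$, with the same $e_0$. Hence $\tau(\sN_e,t)\equiv_eS^m_e(t)$ for $t\in\frac1{qN}\Z_{\ge0}$ and $e\ge e_0$. Together with~\eqref{eq:c2}, this proves the case $j=1$ of the assertion
\begin{equation}\label{eq:final}
\tau\big(\sN_e,\rho-\tfrac1N\big)\equiv_e\tau\big(\sN_e,\rho-\tfrac1{q^jN}\big)\qquad\text{for all }e\ge e_0,\ \rho\in\tfrac1N\Z_{>0}.
\end{equation}
Assume it holds for $j$. Applying $T^r$ to the instance $(e+1,q\rho)$ gives
\[ \tau\big(\sN_e,\rho-\tfrac1{qN}\big)\equiv_e\tau\big(\sN_e,\rho-\tfrac1{q^{j+1}N}\big). \]
Combined with the case $j=1$, this proves~\eqref{eq:final} for $j+1$.

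By monotonicity, all jumps of $\sN_{e_0}$ at order $q^{n+e_0}$ therefore lie in $\frac1N\Z$. If $\xi$ is a jump of $\sN$ at order $q^n$, then $q^{e_0}\xi$ is one of them, by Lemma~\ref{lem:persist}. So $\xi$ is rational. \qed

\section{Rationality in general}

We now prove Theorem~\ref{thm:main}. Let $\xi$ be an $F$-jumping number of $(X,\Delta,\fa)$, and put $\Gamma=K_X+\Delta$.

\subsubsection*{Step 1: Simplifying assumptions}
As $\lambda$ increases to $\xi$, the supports of the sheaves $\tau(X,\Delta,\fa^\lambda)/\tau(X,\Delta,\fa^\xi)$ stabilize to a nonempty closed set. Localizing at one of its points, we may assume that $X=\Spec R$ is local. Choose $\pi\colon Y\to X$ and $\Gamma_Y$ as in Section~\ref{sec:num}.

Adjoin roots of finitely many local equations of a Cartier multiple of $\Gamma_Y$, and normalize. On the resulting finite cover, the pullback of $\Gamma_Y$ is Cartier. By items~(\ref{b:ideal}) and~(\ref{b:cover}) of Proposition~\ref{prp:basic}, we may thus assume that $\Gamma_Y$ is Cartier and that $\xi$ is a jumping number of $t\mapsto\tau(\Gamma,t)$.

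Localize once more, now at a generic point of the stable support of $\tau(\Gamma,\lambda)/\tau(\Gamma,\xi)$. These quotients then have finite length for $\lambda$ close to $\xi$, so they stabilize. Hence there is $\lambda_0<\xi$ with
\begin{equation}\label{eq:stable}
\tau(\Gamma,\lambda)=\tau(\Gamma,\lambda_0)\ne\tau(\Gamma,\xi)\qquad\text{for }\lambda_0\le\lambda<\xi.
\end{equation}
Complete $R$ and extend a coefficient field to its separable closure. By Proposition~\ref{prp:basic}(\ref{b:base}), this preserves~\eqref{eq:stable}. After replacing $Y$ by the normalized blowup of $\fm\O_Y$, we are in Setup~\ref{setup}, and $\sN=\O_Y(-\Gamma_Y)$ is admissible.

By the theorem on formal functions, the submodules $H_k(\sN)$ define the $\fm$-adic topology on $H_0(\sN)$. Submodules are closed in this topology. So~\eqref{eq:stable} shows that $\xi$ is a jump of $\sN$ at some order.

\subsubsection*{Step 2: Making the line bundle recurrent}
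Apply Corollary~\ref{cor:roots} to the point $\sN|_{Y_1}\in B(K)$, obtaining $e_1$ and $q$. By Lemma~\ref{lem:persist}, we may replace $(\sN,\xi)$ by $(\sN^{p^{e_1}},p^{e_1}\xi)$. Choose $n$ such that $\xi$ is a jump of $\sN$ at order $q^n$. There are then a finite extension $K_1$ of $K$ and a $q$-recurrent point $P\in B(K_1)$ with $q^nP=\sN|_{Y_1}$.

Pass to a finite cover of $Y$ whose function field contains $K_1$, and take $K_1$ as the new ground field. Pullback is a homomorphism of Picard schemes, so $P$ remains $q$-recurrent. By Lemma~\ref{lem:persist}, $\xi$ remains a jump at order $q^n$. We may therefore assume $P\in B(K)$.

The line bundle $P^{[q^n]}\otimes\sN^{-1}$ on $Y_{q^n}$ is trivial on $Y_1$. By Lemma~\ref{lem:triv}, it becomes trivial on a further finite cover. This cover again preserves both the recurrence of $P$ and the order of the jump.

\subsubsection*{Step 3: End of proof}
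We have arranged that $\sN|_{Y_{q^n}}\cong P^{[q^n]}$, that $P$ is $q$-recurrent, and that $\xi$ is a jump of $\sN$ at order $q^n$. By Theorem~\ref{thm:rec}, $\xi$ is rational. \qed

\section{Proof of Corollaries}

\subsection*{Proof of Corollary~\ref{cor:generic}}
Let $U\subset X$ be the set of points at which $K_X+\Delta$ is numerically \Q-Cartier. It contains every point of codimension at most two. Indeed, a two-dimensional excellent normal local ring has a projective resolution~\cite{Lip78}. The intersection matrix of the exceptional curves is negative definite, so Mumford's numerical pullback exists.

The set $U$ is also open. A pair $(Y,\Gamma_Y)$ over $\Spec\O_{X,x}$ spreads out to a neighbourhood of $x$. The locus over which $\Gamma_Y$ is numerically trivial is stable under generization. It is constructible, by generic flatness and the openness of $\Pic^\tau$~\cite[Exp.~XIII, Thm.~4.7]{SGA6}. So it is open.

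Thus $Z=X\setminus U$ is closed of codimension at least three and does not depend on $\fa$. Theorem~\ref{thm:main} applies on $U$. \qed

\subsection*{Proof of Corollary~\ref{cor:surface}}
If $\dim X=2$, the set $Z$ of Corollary~\ref{cor:generic} is empty, which proves rationality. A normal surface over an $F$-finite field has finitely many singular points, so discreteness follows from~\cite[Thm.~4.2]{GS18}. \qed

\end{document}
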